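\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\bbZ{\mathbb{Z}}
\newcommand\bbQ{\mathbb{Q}}
\newcommand\bbR{\mathbb{R}}
\newcommand\bbC{\mathbb{C}}
\newcommand\bbF{\mathbb{F}}
\newcommand\bbH{\mathbb{H}}
\newcommand\cO{\mathcal{O}}
\newcommand\cL{\mathcal{L}}
\newcommand\cV{\mathcal{V}}
\newcommand\cA{\mathcal{A}}
\newcommand\bsl{\backslash}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\inj}{inj}
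\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sd}{sd}
\newcommand\tor{\mathrm{tor}}
\newcommand\free{\mathrm{free}}

\begin{document}

\title[Torsion in cohomology over varying number fields]{Growth of torsion in the cohomology of arithmetic groups over varying number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the limit formula of Bergeron and Venkatesh along every Benjamini--Schramm convergent sequence of arithmetic lattices whose cohomology with the given strongly acyclic coefficients is finite. The lattices need not be cocompact, torsion free or commensurable, and their $\bbQ$-rank is arbitrary. It follows that, for number fields $F$ of fixed degree with one complex place, the torsion in the cohomology of $\PSL(2,\cO_F)$ grows exponentially in $|D_F|^{3/2}$. For complex cubic fields, and for $\PGL(2)$ over imaginary quadratic fields, we find the exact rate in every degree.
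\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected linear semi-simple Lie group without compact factors and let $K\subset G$ be a maximal compact subgroup. Equip $X=G/K$ with an invariant metric and put $n=\dim X$. Fix a faithful representation $\rho\colon G\to\GL(V)$ on a finite dimensional real vector space. If a lattice $\Gamma\subset G$ preserves a lattice $L\subset V$, then the groups $H^q(\Gamma;L)$ are finitely generated. Their torsion is of arithmetic interest: for general linear groups over totally real and CM fields, Scholze \cite{Sch} attached Galois representations to torsion classes. We are concerned with its size.

The expected answer depends on the fundamental rank $\delta(G)=\rank\mathfrak g_\bbC-\rank\mathfrak k_\bbC$. We call $\rho$ \emph{strongly acyclic} if no irreducible constituent of $V\otimes\bbC$ is isomorphic to its twist by the Cartan involution. Let $t^{(2)}(\rho)$ be the $L^2$-torsion of $X$ per unit volume with coefficients in $V\otimes\bbC$, normalized as in \cite{BV}. By \cite[Proposition 5.2]{BV}, it vanishes if $\delta(G)\ne1$, and $(-1)^{(n-1)/2}t^{(2)}(\rho)>0$ if $\delta(G)=1$. For strongly acyclic $\rho$ and an exhausting tower of congruence subgroups $\Gamma_j$ of a cocompact lattice, Bergeron and Venkatesh \cite{BV} proved that
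\begin{equation}\label{bv}
\lim_{j\to\infty}\sum_q(-1)^{q+1}\frac{\log|H^q(\Gamma_j;L)|}{\vol(\Gamma_j\bsl X)}=t^{(2)}(\rho).
\end{equation}
They conjectured that a single degree is responsible for this growth, and \cite{AGMY} extends the conjecture to groups which are not cocompact.

For a lattice $\Gamma$ and $M=\Gamma\bsl X$, put $\inj(x)=\frac12\min_{\gamma\neq1}d(x,\gamma x)$ and $M_{<R}=\{\inj<R\}$. A sequence $M_j$ converges to $X$ in the sense of Benjamini and Schramm, or \emph{BS-converges}, if $\vol((M_j)_{<R})/\vol(M_j)\to0$ for every $R$. It was observed in \cite{7s} that, for compact manifolds with injectivity radius bounded below, the tower in \eqref{bv} can be replaced by any BS-convergent sequence.

Less is known in the presence of cusps. Congruence subgroups of a Bianchi group were studied by Pfaff \cite{Pf} and Raimbault \cite{Ra}, and hyperbolic manifolds of higher dimension by M\"uller and Rochon \cite{MR1}. In \cite{MR2}, which is our starting point, M\"uller and Rochon obtain exponential growth for principal congruence subgroups of $\SL(2,\cO_F)$, where $F$ has one complex place and at least two real places. Berland \cite{Be} has further results in $\bbQ$-rank one. These works compare analytic and Reidemeister torsion on a non-compact space, and control the former by the trace formula, see \cite{MzM}. In all of them the number field is fixed. To our knowledge, exponential growth was not known for the groups $\PSL(2,\cO_F)$ themselves as $F$ varies. (For non-commensurable lattices of higher rank, Slutsky \cite{Sl} has proved subexponential growth in first homology with trivial coefficients.)

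Our main result imposes no condition on the cusps, on the $\bbQ$-rank or on the commensurability classes.

\begin{theorem}\label{main}
Let $\rho$ be strongly acyclic. Let $\Gamma_j\subset G$ be lattices such that $M_j=\Gamma_j\bsl X$ BS-converges to $X$. For each $j$, let $L_j\subset V$ be a $\Gamma_j$-invariant lattice, and let $S_j\neq0$ be a free abelian group of finite rank on which $\Gamma_j$ acts through a finite quotient. If $H^*(\Gamma_j;V\otimes S_j)=0$ for all $j$, then
\[
\lim_{j\to\infty}\sum_{q=0}^n(-1)^{q+1}\frac{\log|H^q(\Gamma_j;L_j\otimes S_j)|}{\rank(S_j)\vol(M_j)}=t^{(2)}(\rho).
\]
\end{theorem}

\begin{remark}
The main case is $S_j=\bbZ$. The twist lets the theorem reach groups such as $\SL(3,\bbZ)$, for which the untwisted cohomology is in general infinite; see Lemma~\ref{cuspidal}.
\end{remark}

The proof uses neither the trace formula nor analytic torsion on non-compact spaces. We work with the cochain complex of the thick part of $M$, whose boundary may create very small eigenvalues. The spectral gap of the complete space $M$ shows that this complex is, up to a bounded real homotopy, a retract of its boundary part. The boundary part is an \emph{integral} complex with $o(\vol M)$ cells, so the product of its nonzero eigenvalues cannot be small. This replaces all analysis in the cusps. Several tools are borrowed. The Morse function is Gelander's \cite{Ge}, the use of integrality goes back to L\"uck \cite{Lu}, the comparison of spectra under bounded homotopies to Gromov and Shubin \cite{GS}, and the use of Whitney forms to Dodziuk \cite{Do}. The random nets are like those of \cite{ABBG}.

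If $G$ is not simple, a single representation works for all non-cocompact irreducible lattices at once.

\begin{theorem}\label{products}
Assume that $G$ has trivial center, is not simple, and has $\delta(G)=1$. There are infinitely many $\rho$ with the following properties. Every irreducible non-cocompact lattice $\Gamma\subset G$ preserves a lattice $L\subset V$, and the groups $H^q(\Gamma;L)$ are finite. For every sequence of such lattices $\Gamma_j$ which are congruence and pairwise non-conjugate, and for every choice of the $L_j$,
\[
\lim_{j\to\infty}\sum_{q=0}^n(-1)^{q+\frac{n+1}2}\frac{\log|H^q(\Gamma_j;L_j)|}{\vol(\Gamma_j\bsl X)}=|t^{(2)}(\rho)|>0.
\]
\end{theorem}

We now turn to the groups of \cite{MR2}. Let $F$ be a number field with one complex place and $r_1$ real places, of degree $m=r_1+2$ and discriminant $D_F$. Let $E$ be the \'etale $\bbQ$-algebra of degree $m!$ whose complex points are the orderings of the embeddings $F\to\bbC$. It comes with $m$ maps $\iota_i\colon F\to E$. For $\mathbf k=(k_1,\dots,k_m)$, with the $k_i\ge0$ distinct and of even sum, put
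\[
L_F=\Sym^{k_1}(\cO_E^2)\otimes_{\cO_E}\cdots\otimes_{\cO_E}\Sym^{k_m}(\cO_E^2),
\]
where $\GL(2,\cO_F)$ acts on the $i$th factor through $\iota_i$. With $a=\frac{k+l+2}2$ and $b=\frac{|k-l|}2$, set
\[
\omega(k,l)=a^3-b^3+3ab(a-b),\qquad
c(\mathbf k)=\frac{1}{24\pi^3(2\pi^2)^{r_1}}\sum_{w\in\mathfrak S_m}\omega(k_{w(1)},k_{w(2)})\prod_{i\ge3}(k_{w(i)}+1).
\]

\begin{theorem}\label{sl2}
Fix $r_1\ge1$ and $\mathbf k$. Let $F$ range over the fields of signature $(r_1,1)$, and $\Gamma$ over the subgroups of finite index $I$ in $\PSL(2,\cO_F)$. Then the groups $H^q(\Gamma;L_F)$ are finite, and as $I\,|D_F|\to\infty$,
\[
\sum_{q=0}^{2r_1+3}(-1)^{q+r_1}\log|H^q(\Gamma;L_F)|\ \sim\ c(\mathbf k)\,I\,\zeta_F(2)\,|D_F|^{3/2}.
\]
\end{theorem}

This is new even for a fixed field, since it covers $r_1=1$, which is left open in \cite{MR2}, and all subgroups of finite index. For fields of small degree we can separate the cohomological degrees.

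\begin{theorem}\label{single}
\textup{(1)} Let $F$ range over the complex cubic fields, and assume that the $k_i$ are not all even. As $|D_F|\to\infty$,
\[
\log|H^3(\PSL(2,\cO_F);L_F)|\sim c(\mathbf k)\,\zeta_F(2)\,|D_F|^{3/2}.
\]
\textup{(2)} Let $F$ range over the imaginary quadratic fields, and assume that $k_1,k_2$ are odd. As $|D_F|\to\infty$,
\[
\log|H^2(\PGL(2,\cO_F);L_F\otimes\det)|\sim\tfrac12c(\mathbf k)\,\zeta_F(2)\,|D_F|^{3/2}.
\]
Moreover $\log|H^2(\PSL(2,\cO_F);L_F)_{\tor}|\ge(\frac12-o(1))\,c(\mathbf k)\zeta_F(2)|D_F|^{3/2}$.

For the groups and modules in the two displayed formulas, the cohomology in each other degree has order $\exp(o(|D_F|^{3/2}))$.
\end{theorem}

For instance, the leading constant is $113/(24\pi^5)$ in (1) for $\mathbf k=(0,1,3)$, and $11/(6\pi^3)$ in (2) for $\mathbf k=(1,3)$.

\begin{remark}
The spectral gap is essential, so we say nothing about trivial coefficients. We also do not separate the degrees when $r_1\ge2$, and we do not treat the regulators that appear when $H^*(\Gamma;V\otimes S)\neq0$.
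\end{remark}

In \S\ref{s.geo} we describe the thin part uniformly in $\Gamma$ and build nerves. In \S\ref{s.lat} we express the torsion in cohomology by determinants. The small eigenvalues are bounded in \S\ref{s.small}, and Theorem~\ref{main} is proved in \S\ref{s.l2}. Acyclic modules are constructed in \S\ref{s.acy}, and the other theorems are deduced in \S\ref{s.growth}.

\section{Geometry of the thin part}\label{s.geo}

Fix admissible inner products on $V$ and $\mathfrak g$, so that $K$ acts by orthogonal and $\mathfrak p$ by symmetric operators. For $x=gK$ put $|v|_x=|\rho(g)^{-1}v|$, and likewise on $\mathfrak g$. Then
\begin{equation}\label{lip}
|v|_y\le e^{Cd(x,y)}|v|_x .
\end{equation}
Throughout \S\S\ref{s.geo}--\ref{s.l2}, the word ``bounded'', the constants $C,c>0$ and the constants in $O(\cdot)$ depend only on $G$, $\rho$ and the chosen metrics. We fix one triple $(\Gamma,L,S)$ as in Theorem~\ref{main}, with $\Gamma$ acting faithfully on $X$, and put $M=\Gamma\bsl X$, $\cL=L\otimes S$ and $\nu=\rank S$.

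Let $\ell(x)$ be the infimum of $|\log\gamma|_x$ over the unipotent elements $\gamma\neq1$ of $\Gamma$.

\begin{lemma}\label{mult}
If $\ell(x)\ge\epsilon$, then the number of $\gamma\in\Gamma$ with $d(x,\gamma x)\le R$ is bounded in terms of $\epsilon$ and $R$.
\end{lemma}

\begin{proof}
Write $x=gK$. Suppose that $g^{-1}\gamma g$ lies in a small enough neighborhood of $1$, depending on $\epsilon$. The characteristic polynomial of $\rho(\gamma)$ is integral and close to that of the identity, hence equal to it. So $\gamma$ is unipotent with $|\log\gamma|_x<\epsilon$, and $\gamma=1$. Thus $g^{-1}\Gamma g$ is uniformly discrete, and the claim follows by comparing Haar measures.
\end{proof}

Choose $\epsilon_0$ so small that $\exp\{Y:|Y|<\epsilon_0\}$ is a Zassenhaus neighborhood \cite[8.16]{Rag} and moves the base point by less than $1$. Let $f\colon(0,\infty)\to[0,\infty)$ be smooth, with $f=0$ on $[\epsilon_0,\infty)$, $f'<0$ on $(0,\epsilon_0)$ and $f(0+)=\infty$. Put
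\[
\psi(x)=\sum_{\gamma\neq1\ \mathrm{unipotent}}f(|\log\gamma|_x).
\]
This function is smooth and $\Gamma$-invariant, and it vanishes where $\inj\ge1$. An upper bound for $\psi$ gives a positive lower bound for $\ell$. The converse holds by Lemma~\ref{mult}. Both bounds are independent of $\Gamma$.

\begin{lemma}\label{core}
For $a>0$, the set $\{\psi\le a\}$ is compact modulo $\Gamma$ and is an equivariant deformation retract of $X$.
\end{lemma}

\begin{proof}
By Lemma~\ref{mult}, unit balls of $M$ centered in $\{\psi\le a\}$ have volume bounded below. As $\vol(M)<\infty$, the function $\psi$ is proper on $M$.

Suppose that $\psi(x)>0$. The elements which contribute to $\psi(x)$ are unipotent and lie in a connected nilpotent subgroup. They therefore generate a unipotent group, which lies in the unipotent radical of a minimal parabolic subgroup. Choose the split component $\mathfrak a$ of the latter symmetric at $x$, and let $H$ be in its open positive chamber. For $Y=\sum_{\alpha>0}Y_\alpha$ we have
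\[
|Y|^2_{\exp(tH)x}=\sum_\alpha e^{-2t\alpha(H)}|Y_\alpha|_x^2 .
\]
Hence $\psi$ has positive derivative in the direction $H$. So $\psi$ has no positive critical value, and its gradient flow gives the retraction.
\end{proof}

The lattice $L$ can be very skew at points where $\ell$ is large, so we need to control it on average. Choose a filtration of $L$ by primitive $\Gamma$-submodules $L^i$ whose successive quotients are irreducible over $\bbQ$. By the Borel density theorem $L^i_\bbR$ is $G$-invariant. So is the orthogonal complement $V_i$ of $L^{i-1}_\bbR$ in $L^i_\bbR$. Scaling the $V_i$ replaces $L$ by an isomorphic module. We may therefore assume that each $L^i/L^{i-1}$, viewed in $V_i$, has covolume one. This then holds for every norm $|\cdot|_x$.

Let $\hgt(x)$ be the least $h\ge0$ such that all nonzero vectors of these quotients satisfy $|v|_x\ge e^{-h}$. The function $\hgt$ is $\Gamma$-invariant, and Lipschitz by \eqref{lip}.

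\begin{lemma}\label{height}
We have $\int_M\hgt^2\le C\vol(M)$.
\end{lemma}

\begin{proof}
We use the following case of \cite[Theorem 5.2]{KM}. Let $u_t$ be a unipotent one-parameter group acting on a Euclidean space, and let $\Lambda$ be a lattice of covolume one. Assume that every primitive sublattice of $\Lambda$ has covolume at least $1$ at some time in $[0,T]$. Then the set of $t\in[0,T]$ for which $u_t\Lambda$ has a nonzero vector of length less than $\epsilon$ has measure at most $C\epsilon^cT$. The constants depend only on the dimension.

Let $u_t\subset G$ be unipotent and nontrivial in every simple factor. Let $\Delta$ be a proper nonzero primitive sublattice of $L^i/L^{i-1}$. If $gu_tg^{-1}$ fixed $\bigwedge^{\rank\Delta}\Delta$ for a set of $g$ of positive measure, it would do so for all $g$. Then $\Delta_\bbR$ would be $G$-invariant, contrary to irreducibility.

So for almost every $g$, the covolume of each such $\Delta$ at the point $gu_tK$ is unbounded as $t\to\infty$. Only finitely many $\Delta$ have covolume less than $1$ at $t=0$, so the cited theorem applies for all large $T$. Birkhoff's theorem on $\Gamma\bsl G$ now gives $\vol\{\hgt>h\}\le Ce^{-ch}\vol(M)$.
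\end{proof}

The size of the thin part will be measured by
\begin{equation}\label{sdef}
s=\nu\int_{M_{<101}}(1+\hgt)\le C\nu\sqrt{\vol(M_{<101})\vol(M)},
\end{equation}
where the inequality follows from Lemma~\ref{height} and Cauchy--Schwarz.

A \emph{net} is the preimage $\cV\subset X$ of a $1$-separated subset of $M$ such that every point of $M$ is at distance less than $2$ from it. Let $N$ be the nerve of the cover of $X$ by the open balls $B_v=B(v,3)$, $v\in\cV$. It is a locally finite $\Gamma$-complex. The circumcenter $z_\sigma$ of the vertices of a simplex $\sigma$ lies in $\bigcap_{v\in\sigma}B_v$.

Fix a smooth function $\beta\ge0$, equal to $1$ on $[0,2]$ and to $0$ on $[5/2,\infty)$. Let $\phi_v$ be the partition of unity obtained by normalizing the functions $\beta(d(v,\cdot))$.

Put $Y_1=\{\psi\le1\}$. By \eqref{lip} there is a constant $a$ such that $Y_2=\{\psi\le a\}$ contains the $6$-neighborhood of $Y_1$. Call a vertex $v$ \emph{good} if $\inj(v)\ge100$, and \emph{bad} otherwise. We use four full subcomplexes of $N$:
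\begin{itemize}
\item $N_0$ is spanned by the good vertices;
\item $N_i$, for $i=1,2$, is spanned by the vertices $v$ such that $B_v$ meets $Y_i$;
\item $N_b$ is spanned by the bad vertices of $N_1$.
\end{itemize}
If $U_i$ is the union of the balls belonging to $N_i$, then
\begin{equation}\label{sandwich}
U_0\subset Y_1\subset U_1\subset Y_2\subset U_2 .
\end{equation}

By Lemma~\ref{mult}, the following are bounded within distance $50$ of $Y_2$: the valence of $N$, the orders of the stabilizers, and each derivative of the $\phi_v$. In this region, balls of radius $1/2$ in $M$ have volume at least $c$. So $N_2$ has bounded dimension and at most $C\vol(M)$ orbits of simplices. Moreover
\begin{equation}\label{badsum}
\nu\sum_\sigma(1+\hgt(z_\sigma))\le Cs,
\end{equation}
where the sum runs over the orbits of simplices of $N_2$ that have a bad vertex. These include the simplices outside $N_0$, those of $N_b$, and those with nontrivial stabilizer. All the bounds are independent of the net.

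\section{Complexes of Euclidean lattices}\label{s.lat}

We say that a Euclidean lattice $A$ has \emph{size at most $t$} if $\rank A\le t$, $\covol(A)\le e^t$, and every subgroup of $A$ has covolume at least $e^{-t}$ in its real span.

Sizes are subadditive in extensions, with the induced and quotient norms. Indeed, a subgroup can be intersected with the kernel and projected to the quotient. If $\varphi\colon A\to A'$ is a homomorphism of norm at most $\Lambda\ge1$, then
\begin{equation}\label{maps}
\begin{aligned}
&\covol(A)\ge(e\Lambda)^{-t}&&\text{if $\varphi$ is injective and $A'$ has size at most $t$},\\
&\covol(\varphi(A))\le(e^2\Lambda)^{t}&&\text{if $A$ has size at most $t$}.
\end{aligned}
\end{equation}
The second bound follows from $\covol(A/\ker\varphi)=\covol(A)/\covol(\ker\varphi)$.

Let $A^*$ be a finite complex of Euclidean lattices, with differentials $\delta_q$. Let $Z^q$ be the group of cocycles and $B^q$ the primitive closure of the group of coboundaries. We give $H^q(A)_{\free}=Z^q/B^q$ the quotient norm. The product of the nonzero singular values of $\delta_q$ is
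\begin{equation}\label{det}
{\det}'\delta_q=|H^{q+1}(A)_{\tor}|\,\covol(B^{q+1})\,\covol(Z^q)\,\covol(A^q)^{-1}.
\end{equation}
Hence $\Theta(A):=\sum_q(-1)^q\log{\det}'\delta_q$ satisfies
\begin{equation}\label{theta}
\Theta(A)=\sum_q(-1)^q\big(\log\covol H^q(A)_{\free}-\log|H^q(A)_{\tor}|-\log\covol A^q\big).
\end{equation}

\begin{lemma}\label{small}
Assume that each $A^q$ has size at most $t$ and that $\|\delta_q\|\le\Lambda$, with $\Lambda\ge1$. Put $t'=(3+\log\Lambda)t$. Then $\log|H^q(A)_{\tor}|\le t'$, the lattice $H^q(A)_{\free}$ has size at most $t'$, and the nonzero singular values $\lambda$ of $\delta_q$ satisfy $\sum\log^+(1/\lambda)\le t'$.
\end{lemma}

\begin{proof}
The left side of \eqref{det} is at most $\Lambda^t$. On the right, the first factor is at least $1$ and the other three are at least $e^{-t}$. This bounds the torsion. It also shows that $\covol(B^q)$ and $\covol(Z^q)$ are at most $\Lambda^te^{2t}$, which gives the size of $Z^q/B^q$. Finally ${\det}'\delta_q\ge e^{-3t}$, and $\sum\log^+(1/\lambda)=\sum\log^+\lambda-\log{\det}'\delta_q$.
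\end{proof}

Filter $S$ by primitive submodules with $\bbQ$-irreducible quotients. Choose a $\Gamma$-invariant inner product on $S_\bbR$ for which these quotients have covolume one. Their canonical filtrations \cite{Gr} are $\Gamma$-invariant, hence trivial, so all their subgroups have covolume at least one. Thus $S$ has size at most $\nu$.

By Minkowski's theorem, $(L,|\cdot|_x)$ has a filtration with quotients of rank one whose covolumes are $\exp(O(1+\hgt(x)))$. It follows that, for the tensor product norm at $x$,
\begin{equation}\label{sizeL}
\cL\text{ has covolume one and size at most }C\nu(1+\hgt(x)).
\end{equation}

For invariant subcomplexes $A'\subset A\subset N_2$, let $C^*(A,A')$ be the complex of $\Gamma$-equivariant alternating cochains on $A$ with values in $\cL$ that vanish on $A'$. Put
\[
|c|^2=\sum_{\sigma\in\Gamma\bsl A}|c(\sigma)|^2_{z_\sigma}.
\]
The differentials have bounded norm. The summand belonging to $\sigma$ is the lattice of invariants of $\Gamma_\sigma$ in $\cL$, twisted by the orientation character of $\sigma$. It contains the image of the norm operator of $\Gamma_\sigma$ with finite index. By \eqref{maps} and \eqref{sizeL}, its size is at most $C\nu(1+\hgt(z_\sigma))$. So \eqref{badsum} gives
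\begin{equation}\label{three}
C^q(N_b),\quad C^q(N_1,N_0)\quad\text{and}\quad C^q(N_2,N_1)\quad\text{have size at most }Cs.
\end{equation}
Summands with trivial stabilizer have covolume one, so also $\log\covol C^q(N_1)=O(s)$.

Write $\widehat H^*$ for Farrell cohomology. It agrees with $H^*$ above the virtual cohomological dimension \cite[X.3]{Br}.

\begin{proposition}\label{torsion}
For each $q$ we have $\log|\widehat H^q(\Gamma;\cL)|\le C_qs$. Moreover,
\[
\sum_{q=0}^n(-1)^{q+1}\log|H^q(\Gamma;\cL)|=\Theta(C^*(N_1))+O(s).
\]
\end{proposition}

\begin{proof}
Consider the spectral sequence of equivariant cohomology \cite[VII.7]{Br}. Its bottom row is $C^*(A,A')$. The other entries are products of groups $H^j(\Gamma_\sigma;\cL)$ with $j>0$, again twisted by orientation characters. Such a group has order at most $e^{C_j\nu}$, and is trivial if $\Gamma_\sigma=1$. By \eqref{badsum}, in each degree the natural map
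\begin{equation}\label{edge}
H^q(C^*(A,A'))\to H^q_\Gamma(A,A';\cL)
\end{equation}
has kernel and cokernel of order at most $e^{C_qs}$.

The analogous spectral sequence for Farrell cohomology \cite[X.4]{Br} gives the bound $\log|\widehat H_\Gamma^q(N_1;\cL)|\le C_qs$. The retraction onto $Y_1$, followed by $x\mapsto\sum\phi_v(x)v$, is an equivariant map $X\to|N_1|$. Hence $\widehat H^q(\Gamma;\cL)$ injects into $\widehat H^q_\Gamma(N_1;\cL)$. This proves the first claim, and shows that $\log|H^q(\Gamma;\cL)|\le C_qs$ for $q>n$.

Since the balls are convex, the nerve theorem identifies $H^*_\Gamma(N_i;\cL)$ with $H^*_\Gamma(U_i;\cL)$, compatibly with inclusions. By Lemma~\ref{core}, $H^q_\Gamma(Y_i;\cL)$ is the finite group $H^q(\Gamma;\cL)$. Thus \eqref{sandwich} has three consequences:
\begin{enumerate}
\item[(a)] $H^q(\Gamma;\cL)$ injects into $H^q_\Gamma(N_1;\cL)$;
\item[(b)] its image equals the image of $H^q_\Gamma(N_2;\cL)$;
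\item[(c)] the restriction $H^q_\Gamma(N_1;\cL)\to H^q_\Gamma(N_0;\cL)$ has finite image.
\end{enumerate}
By (a) and (b), the sequence
\[
0\to H^q(\Gamma;\cL)\to H^q_\Gamma(N_1;\cL)\to H^{q+1}_\Gamma(N_2,N_1;\cL)
\]
is exact. The last group has torsion of order $e^{O(s)}$, by \eqref{edge}, \eqref{three} and Lemma~\ref{small}. So, in the bounded range of degrees that matters,
\[
\log|H^q(C^*(N_1))_{\tor}|=\log|H^q(\Gamma;\cL)|+O(s).
\]

It remains to estimate the free parts. By (b), the connecting map
\[
H^q(C^*(N_1))_{\free}\to H^{q+1}(C^*(N_2,N_1))_{\free}
\]
is injective. By (c), the map
\[
H^q(C^*(N_1,N_0))_{\free}\to H^q(C^*(N_1))_{\free}
\]
has finite cokernel. Both maps have bounded norm. From \eqref{three}, Lemma~\ref{small} and the two bounds in \eqref{maps}, we get $\log\covol H^q(C^*(N_1))_{\free}=O(s)$. Now apply \eqref{theta}.
\end{proof}

\section{Small eigenvalues}\label{s.small}

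In this section cochains have values in $V\otimes S$. Let $\Delta$ be the Hodge Laplacian on square integrable forms on $M$ with values in the corresponding flat bundle. Since $\rho$ is strongly acyclic,
\begin{equation}\label{gap}
\Delta\ge c>0\quad\text{in all degrees, with $c$ independent of $\Gamma$ and $S$.}
\end{equation}
Indeed, Kuga's formula expresses $\Delta$ through the Casimir operator of the unitary representation induced from $S\otimes\bbC$. The inequality behind \cite[Lemma 4.1]{BV}, taken from \cite[II.6.12]{BW}, holds for every irreducible unitary representation of $G$. It therefore holds for direct integrals of them, and cocompactness is not needed.

\begin{proposition}\label{homotopy}
There are linear maps $P\colon C^q(N_1,N_b)\to C^{q-1}(N_1)$ of bounded norm such that $\delta P+P\delta$ is the inclusion.
\end{proposition}

\begin{proof}
A cochain $c\in C^q(N_1,N_b)$ is supported on simplices with a good vertex. Every simplex of $N$ with a good vertex lies in $N_1$. So extension by zero to $N$ commutes with $\delta$. Define the Whitney form
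\[
W(c)=\sum_{v_0,\dots,v_q}c(v_0,\dots,v_q)\,\phi_{v_0}\,d\phi_{v_1}\wedge\dots\wedge d\phi_{v_q}.
\]
It is smooth, equivariant and compactly supported modulo $\Gamma$. We have $dW=W\delta$ and $\|\Delta^kW(c)\|_{L^2}\le C_k|c|$.

Put $\eta(c)=d^*\Delta^{-1}W(c)$. As $M$ is complete, $d\eta(c)+\eta(\delta c)=W(c)$. By \eqref{gap}, $\|\Delta^k\eta(c)\|_{L^2}\le C_k|c|$ for all $k\ge0$. Apply interior elliptic estimates on the balls $B(v,4)\subset X$, with $v$ a vertex of $N_1$. Their images in $M$ overlap with bounded multiplicity, so
\begin{equation}\label{sup}
\sum_{v\in\Gamma\bsl N_1}\sup_{B_v}|\eta(c)|^2\le C|c|^2 .
\end{equation}

Let $N'$ be the barycentric subdivision of $N$, and $\sd$ the subdivision map on chains. To a simplex $\xi=(\sigma_0\subset\dots\subset\sigma_q)$ of $N'$, attach the geodesic simplex $z(\xi)=[z_{\sigma_0},\dots,z_{\sigma_q}]$, defined by iterated coning. It has bounded volume, and by convexity it lies in $\bigcap_{v\in\sigma_0}B_v$. Integration over $z(\sd\sigma)$ defines a chain map $I$ from equivariant forms to equivariant cochains. On $N_1$ we have $|I\eta(c)|\le C|c|$ by \eqref{sup}, and
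\begin{equation}\label{IW}
\delta I\eta(c)+I\eta(\delta c)=IW(c).
\end{equation}

It remains to compare $IW$ with the identity. Write $W(c)=\sum_\tau c(\tau)w_\tau$, with scalar forms $w_\tau$. Define two equivariant, augmentation preserving chain maps from $C_*(N';\bbR)$ to $C_*(N;\bbR)$:
\[
T(\xi)=\sum_\tau\Big(\int_{z(\xi)}w_\tau\Big)\tau,\qquad
Q(\xi)=\text{the average of }[v_0,\dots,v_q]\text{ over all }v_i\in\sigma_i .
\]
Then $T\circ\sd$ is the transpose of $IW$. The map $Q\circ\sd$ is the identity, because it is carried by the simplices themselves.

Both $T(\xi)$ and $Q(\xi)$ lie in the closed star $\{\tau:\tau\cup\sigma_0\in N\}$. The stars attached to the faces of $\xi$ are contained in this one. The average $\kappa_{\sigma_0}$ of the cone operators at the vertices of $\sigma_0$ contracts the augmented chain complex of the star. So the recursion
\[
D(\xi)=\kappa_{\sigma_0}\big(Q\xi-T\xi-D\partial\xi\big)
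\]
defines an equivariant homotopy with $\partial D+D\partial=Q-T$. If $\xi$ lies in $N_1$, then $D(\xi)$ is a combination of boundedly many nearby simplices with bounded coefficients. By \eqref{IW}, the restriction to $N_1$ of $P(c)=I\eta(c)+c\circ D\circ\sd$ has the required properties.
\end{proof}

\begin{proposition}\label{smallev}
There is a constant $c_0>0$ such that the singular values $\lambda\in(0,c_0)$ of the differentials of $C^*(N_1)$ satisfy $\sum(1+|\log\lambda|)\le Cs$.
\end{proposition}

\begin{proof}
Extend $P$ by zero on the orthogonal complement of $C^*(N_1,N_b)$. The chain map $1-\delta P-P\delta$ vanishes on $C^*(N_1,N_b)$. So it equals $gf$, where $f\colon C^*(N_1)\to C^*(N_b)$ is the restriction and $g$ is a chain map. There is a constant $\Lambda\ge1$ with $\|g\|,\|P\|\le\Lambda$. Put $c_0=1/(2\Lambda)$.

Fix a degree. Let $\lambda_1\le\lambda_2\le\cdots$ and $\lambda'_1\le\lambda'_2\le\cdots$ be the nonzero singular values of $\delta$ on $C^q(N_1)$ and $C^q(N_b)$ respectively. Suppose that $\lambda_j<c_0$, and let $x$ lie in the span of the first $j$ singular vectors. Let $y$ be the component of $fx$ orthogonal to $\ker\delta$.

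Modulo $\ker\delta$ we have $x\equiv gy+P\delta x$. As $x$ is orthogonal to $\ker\delta$, this gives $|x|\le\Lambda|y|+\Lambda\lambda_j|x|$, and so $|x|\le2\Lambda|y|$. Hence $x\mapsto y$ is injective, and
\[
|\delta y|=|f\delta x|\le\lambda_j|x|\le2\Lambda\lambda_j|y| .
\]
By the min-max principle, $\lambda'_j$ exists and $\lambda'_j\le2\Lambda\lambda_j$. Now apply Lemma~\ref{small} to the integral complex $C^*(N_b)$, using \eqref{three}.
\end{proof}

\section{Approximation of the $L^2$-torsion}\label{s.l2}

We shall show that $\Theta(C^*(N_1))$ is, on average over the net, close to a universal multiple of the volume. The multiple is then identified on compact manifolds. We therefore treat two cases together.

In \emph{case I}, the triple $(\Gamma,L,S)$ is as above, and $\tau=\sum_{q=0}^n(-1)^{q+1}\log|H^q(\Gamma;\cL)|$.

In \emph{case II}, $\Gamma$ is cocompact with $\inj\ge100$ everywhere, and it need not preserve a lattice in $V$. We take $\nu=1$, $s=0$, $N_1=N$, $N_b=\emptyset$, and cochains with values in $V$. The proofs in \S\ref{s.small} apply unchanged, and show that $C^*(N)$ is acyclic with no singular value in $(0,c_0)$. Let $\tau$ be the logarithm of the Reidemeister torsion of $(M,V)$. The finite complex $\Gamma\bsl N$ is homotopy equivalent to $M$, and the equivalence is simple because the Whitehead group of $\Gamma$ vanishes \cite{FJ}. All the norms $|\cdot|_x$ give the same volume form on $V$. Hence $\tau=\Theta(C^*(N))$.

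In view of Proposition~\ref{torsion}, in both cases and for every net,
\begin{equation}\label{tau}
\tau=\Theta(C^*(N_1))+O(s).
\end{equation}

\begin{proposition}\label{local}
For each $\epsilon\in(0,1)$ there are numbers $\theta$, $R$ and $C_\epsilon$, depending only on $G$, $\rho$ and $\epsilon$, such that in both cases
\[
|\tau-\theta\nu\vol(M)|\le C\epsilon\,\nu\vol(M)+Cs+C_\epsilon\,\nu\vol(M_{<R}).
\]
\end{proposition}

\begin{proof}
Let $\Lambda>c_0$ be a constant which bounds the differentials of $C^*(N_1)$. We also require it to bound the differentials on $V$-valued $\ell^2$-cochains of the nerve of the balls of radius $3$ centered at any $1$-separated subset of $X$. Choose a continuous function $\varphi$ on $[0,\Lambda^2]$ with $\varphi(0)=0$ and $\varphi=\log$ on $[c_0^2,\Lambda^2]$. Let $p$ be a polynomial within $\epsilon$ of $\varphi$. By \eqref{tau} and Proposition~\ref{smallev},
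\begin{equation}\label{poly}
\tau=\frac12\sum_q(-1)^q\tr p(\delta_q^*\delta_q)+O\big(s+\epsilon\nu\vol(M)\big).
\end{equation}

For a $1$-separated set $\cA\subset X$ and $v\in\cA$, use the $\ell^2$-cochains of its nerve to define
\[
\theta(\cA,v)=\sum_q\frac{(-1)^q}{2(q+1)}\sum_{\sigma\ni v,\ \dim\sigma=q}\tr\,p(\delta_q^*\delta_q)_{\sigma\sigma}.
\]
This function is $G$-invariant and bounded by $C$. It depends only on $\cA\cap B(v,R_1)$, for some $R_1$ determined by $\deg p$. Put $R=10(R_1+k+100)$, where the integer $k$ will be chosen below.

Near a vertex with $\inj(v)\ge R$, the diagonal blocks of $p(\delta_q^*\delta_q)$ on $C^q(N_1)$ can be computed on $X$. The factor $S$ only multiplies their traces by $\nu$. Every other orbit of simplices contributes $O(\nu)$ to the trace. So \eqref{poly} becomes
\begin{equation}\label{sumv}
\tau=\nu\sum_{v\in\Gamma\bsl\cV,\ \inj(v)\ge R}\theta(\cV,v)+O\big(s+\epsilon\nu\vol(M)+\nu\vol(M_{<R+1})\big).
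\end{equation}

We now choose the net at random. Let $\Pi_1,\dots,\Pi_k$ be independent Poisson processes of intensity one on $M$. In round $i$, accept a point of $\Pi_i$ if no other point of $\Pi_i$, and no previously accepted point, is at distance less than $1$ from it. Let $\cA$ be the set of accepted points. Add to it a maximal $1$-separated subset of $\{x:d(x,\cA)\ge2\}$. The preimage of the result is a net $\cV$. We also write $\cA$ for the preimage of $\cA$.

Let $\inj(x)\ge2$, and suppose that no point of $B(x,3/2)$ has been accepted before round $i$. With probability at least $c$, the process $\Pi_i$ has exactly one point in $B(x,3/2)$ and that point lies in $B(x,1/2)$. It is then accepted. So the set
\[
\mathcal F=\{x\in M:\inj(x)\ge2,\ d(x,\cA)\ge3/2\}
\]
has expected volume at most $(1-c)^k\vol(M)$.

The balls of radius $1/2$ around the added points with $\inj\ge3$ are disjoint and lie in $\mathcal F$. Each such point affects at most $C(R_1)$ terms of \eqref{sumv}. So replacing $\cV$ by $\cA$ in the sum changes it by at most $C(R_1)\vol(\mathcal F)$. Choose $k$ such that $C(R_1)(1-c)^k\le\epsilon$.

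Whether a point is accepted depends only on the Poisson points within distance $k$ of it. By the homogeneity of $X$, it follows that
\[
\mathbb E\sum_{v\in\Gamma\bsl\cA,\ \inj(v)\ge R}\theta(\cA,v)=\theta\cdot\big(\vol(M)-\vol(M_{<R})\big),
\]
where $\theta$ depends only on $G,\rho,p$ and $k$. The number $\tau$ does not depend on the net. Taking expectations and replacing $R$ by $R+1$ proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By \cite{Bo1} and residual finiteness, there are torsion free cocompact lattices $\Gamma'_j\subset G$ whose injectivity radius tends to infinity. For these, $\tau$ is the logarithm of the analytic torsion, by \cite{Mu} in odd dimensions and by \cite{BZ} in general. By \cite[Theorem 4.5]{BV}, $\tau/\vol\to t^{(2)}(\rho)$. Proposition~\ref{local} in case II thus gives $|\theta-t^{(2)}(\rho)|\le C\epsilon$.

Now take the sequence of the theorem. BS-convergence implies that $\Gamma_j$ acts faithfully on $X$ for large $j$. By \eqref{sdef} it also implies that $s_j=o(\nu_j\vol(M_j))$. Proposition~\ref{local} in case I gives
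\[
\limsup_{j\to\infty}\Big|\frac{\tau_j}{\nu_j\vol(M_j)}-t^{(2)}(\rho)\Big|\le C\epsilon,
\]
and $\epsilon$ is arbitrary.
\end{proof}

\section{Construction of acyclic modules}\label{s.acy}

Let $\Gamma$ be arithmetic and let $\rho$ be strongly acyclic. For a rational parabolic subgroup $P$ with unipotent radical $U$, write $\Gamma_P=\Gamma\cap P$ and $\Gamma_U=\Gamma\cap U$.

\begin{lemma}\label{boundary}
The space $H^*(\Gamma;V\otimes S)$ injects into the cohomology of the Borel--Serre boundary. In particular, it vanishes if $H^*(\Gamma_P;V\otimes S)=0$ for all proper $P$.
\end{lemma}

\begin{proof}
A class in the kernel is represented by a compactly supported closed form $\alpha$. By \eqref{gap}, $\alpha=d(d^*\Delta^{-1}\alpha)$. The cohomology of the boundary is the limit of a spectral sequence built from the $H^*(\Gamma_P;V\otimes S)$, see \cite{BS}.
\end{proof}

\begin{lemma}\label{cuspidal}
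Let $\Gamma$ be a congruence subgroup of a semi-simple $\bbQ$-group $\mathbf G$, of level $K_pK^p$ with $K_p$ hyperspecial. Let $S$ be a lattice in a cuspidal representation of $\mathbf G(\bbF_p)$. Then $H^*(\Gamma;V\otimes S)=0$.
\end{lemma}

\begin{proof}
By strong approximation, $\Gamma_U$ maps onto $U(\bbF_p)$, so it has no invariants in $S$. A finitely generated nilpotent group has no cohomology in a nontrivial irreducible finite dimensional complex module. Indeed, either its center acts nontrivially, or one divides by the center and uses induction. As $\Gamma_U$ acts unipotently on $V$, we get $H^*(\Gamma_U;V\otimes S)=0$. Apply Lemma~\ref{boundary}.
\end{proof}

Over a number field with at least two archimedean places, units can take over the role of $S$.

\begin{proposition}\label{generic}
Let $G$ be as in Theorem~\ref{products}. There are infinitely many faithful strongly acyclic $\rho$ such that every irreducible non-cocompact lattice $\Gamma\subset G$ preserves a lattice in $V$ and has $H^*(\Gamma;V)=0$.
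\end{proposition}

\begin{proof}
By Margulis \cite[IX]{Ma}, $\Gamma$ is an arithmetic subgroup of $\mathbf G(\bbQ)$, where $\mathbf G=\operatorname{Res}_{F/\bbQ}\mathbf H$ and $\mathbf G(\bbR)^0=G$. Here $\mathbf H$ is absolutely simple and adjoint. As $G$ is not simple, $F$ has at least two archimedean places.

Let $\lambda$ be a regular dominant weight in the root lattice. Let $\mathfrak g_0$ be the split $\bbQ$-form of $\mathfrak g_\bbC$. Induce the module of highest weight $\lambda$ from $\operatorname{Aut}(\mathfrak g_0)^0$ to $\operatorname{Aut}(\mathfrak g_0)$. The group $\mathbf G$ is a twist of the split form by a cocycle with values in $\operatorname{Aut}(\mathfrak g_0)$. Twisting the induced module by the same cocycle gives a rational representation of $\mathbf G$. So $\Gamma$ preserves a lattice in its space $V$ of real points.

The complexification of $V$ does not depend on $\mathbf G$, so neither does the isomorphism class of $\rho$. The constituents have highest weights $\lambda'$ obtained from $\lambda$ by diagram automorphisms. Since $\delta(G)>0$, the Cartan involution is outer. Hence $\rho$ is strongly acyclic for $\lambda$ outside finitely many hyperplanes.

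Let $P\subset\mathbf H$ be a proper $F$-parabolic subgroup, and let $\mu$ be the sum of the coroots belonging to $U$. This is a nonzero $F$-rational central cocharacter of a Levi factor. For $u$ in a subgroup of finite index of $\cO_F^\times$, the element $\mu(u)$ lies in $\Gamma_P$ and is central modulo $\Gamma_U$. By the theorems of van Est and Kostant, it acts on the summands of $H^*(\Gamma_U;V\otimes\bbC)$ by scalars
\begin{equation}\label{units}
\prod_{\sigma\colon F\to\bbC}\sigma(u)^{j_\sigma},\qquad j_\sigma=\langle w_\sigma(\lambda'_\sigma+\varrho)-\varrho,\mu\rangle .
\end{equation}
Here $\varrho$ is the half sum of the positive roots and the $w_\sigma$ are Weyl group elements.

If the scalar \eqref{units} equals $1$ for all such $u$, then $j_\sigma+j_{\bar\sigma}$ is independent of $\sigma$, by Dirichlet's unit theorem. With two places available, this is a nontrivial affine condition on $\lambda$. It belongs to a finite list of conditions that depends only on $G$.

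Choose $\lambda$ satisfying none of them. Then on each summand some central element of $\Gamma_P/\Gamma_U$ acts by a scalar different from $1$. So $H^*(\Gamma_P;V)=0$, and Lemma~\ref{boundary} applies.
\end{proof}

Now let $F$ have signature $(r_1,1)$ and put $V=L_F\otimes\bbR$. As a representation of $\SL(2,\bbR)^{r_1}\times\SL(2,\bbC)$, its complexification is
\begin{equation}\label{VC}
\bigoplus_{w\in\mathfrak S_m}\Sym^{k_{w(1)}}\otimes\overline{\Sym^{k_{w(2)}}}\otimes\Sym^{k_{w(3)}}\otimes\dots\otimes\Sym^{k_{w(m)}},
\end{equation}
where the first two factors belong to $\SL(2,\bbC)$. So the isomorphism class of $V$ does not depend on $F$. It is strongly acyclic because the $k_i$ are distinct. We let $G$ be the image of the group in $\GL(V)$. Then $\PSL(2,\cO_F)$ is a lattice in $G$.

\begin{proposition}\label{acyclic}
\textup{(1)} If $r_1\ge1$, then $H^*(\Gamma;V)=0$ for every subgroup $\Gamma\subset\PSL(2,\cO_F)$ of finite index.

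\textup{(2)} If $r_1=0$, $|D_F|>4$ and $k_1,k_2$ are odd, then $H^*(\PGL(2,\cO_F);V\otimes\det)=0$.
\end{proposition}

\begin{proof}
(1) We first show that, if $F$ has a real place,
\begin{equation}\label{parallel}
\prod_\sigma\sigma(u)^{j_\sigma}=1\text{ on a subgroup of finite index of }\cO_F^\times\ \Longrightarrow\ \text{all $j_\sigma$ are equal.}
\end{equation}
Apply $g^{-1}$, for $g\in\operatorname{Aut}(\bbC)$, and take absolute values. Dirichlet's theorem gives $j_{g\sigma}+j_{g\bar\sigma}=\frac2m\sum_{\sigma'}j_{\sigma'}$ for all $\sigma$. Now take $\sigma$ real and use that $\operatorname{Aut}(\bbC)$ is transitive on the embeddings.

At a cusp, $\operatorname{diag}(u,u^{-1})$ acts on $H^*(\Gamma_U;V\otimes\bbC)$ by scalars as in \eqref{units}, where the numbers $|j_\sigma+1|$ are a permutation of the $k_i+1$. These are distinct, so no summand is trivial, by \eqref{parallel}. We conclude as in Proposition~\ref{generic}.

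(2) A line in $F^2$ meets $\cO_F^2$ in a direct summand. So the stabilizer of any cusp contains an element of determinant $-1$ which equals $\operatorname{diag}(1,-1)$ in an adapted basis $e_1,e_2$ of $F^2$. For a single factor $\Sym^k$, the cohomology of the unipotent Lie algebra is spanned by $e_1^k$ and $e_2^k\otimes dz$. The element acts on these by $1$ and $(-1)^{k+1}$. As $k_1,k_2$ are odd, it acts by $-1$ on all of $H^*(\Gamma_U;V\otimes\det)$. Apply Lemma~\ref{boundary}.
\end{proof}

\section{Exponential growth of torsion in cohomology}\label{s.growth}

We need two results on BS-convergence. By Levit \cite{Le}, if $G$ has higher rank, then the quotients by any sequence of pairwise non-conjugate irreducible congruence lattices BS-converge to $X$. By \cite[Theorem A]{FR}, see also \cite{Ra2}, the same holds for pairwise non-commensurable arithmetic lattices in $\PGL(2,\bbC)$.

\begin{proof}[Proof of Theorem~\ref{products}]
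Combine Proposition~\ref{generic}, Levit's theorem and Theorem~\ref{main} with $S_j=\bbZ$.
\end{proof}

Give $\bbH^2$ and $\bbH^3$ curvature $-1$. By \cite[5.9.3]{BV}, the $L^2$-torsion of $\bbH^3$ for $\Sym^k\otimes\overline{\Sym^l}$ is $-\omega(k,l)/6\pi$. The $L^2$-Euler characteristic of $\bbH^2$ for $\Sym^k$ is $-(k+1)/2\pi$ per unit area. The covolume of $\PSL(2,\cO_F)$ is $2|D_F|^{3/2}\zeta_F(2)/(\pi^{r_1}\cdot8\pi^2)$, see \cite{Bo2}. By \eqref{VC} and the product formula for torsion,
\begin{equation}\label{const}
t^{(2)}(\rho)\vol(\PSL(2,\cO_F)\bsl X)=(-1)^{r_1+1}c(\mathbf k)\,\zeta_F(2)\,|D_F|^{3/2}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{sl2}]
Since $F$ has a real place and infinitely many units, every subgroup of finite index is a congruence subgroup \cite{Se}. Any sequence with $I|D_F|\to\infty$ has a subsequence with strictly increasing covolumes, and this subsequence BS-converges by Levit's theorem. Now apply Proposition~\ref{acyclic}(1), Theorem~\ref{main} and \eqref{const}.
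\end{proof}

\begin{proof}[Proof of Theorem~\ref{single}]
Call a finite group \emph{negligible} if its order is $\exp(o(|D_F|^{3/2}))$. By Proposition~\ref{torsion} and \eqref{sdef}, each Farrell cohomology group is negligible. In particular, so is the cohomology in each degree $q\ge n$. The groups $H^0$ vanish. Let $h_F$ and $R_F$ be the class number and the regulator. We use Landau's bound $h_FR_F\ll|D_F|^{1/2}(\log|D_F|)^2$, and that $R_F$ is bounded below. Implied constants now depend only on $\mathbf k$.

(1) Put $\Gamma=\PSL(2,\cO_F)$. By Theorem~\ref{sl2} it suffices to show that $H^1$, $H^2$ and $H^4$ are negligible. Let $L$ be $L_F$ or its dual, and let $A=L\otimes\bbR/\bbZ$. As $V$ is self-dual and acyclic, $H^{q+1}(\Gamma;L)=H^q(\Gamma;A)$.

Let $u$ be a fundamental unit and $t=\operatorname{diag}(u,u^{-1})$. The $k_i$ do not all have the same parity, since their sum is even and they are not all even. So \eqref{parallel} shows that $t$ has no eigenvalue $1$ on $V$. The eigenvalues of $t$ are at most $e^{CR_F}$ in absolute value. Hence
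\begin{equation}\label{fixed}
|A^t|=|L/(t-1)L|=|\det(t-1)|\le e^{CR_F}.
\end{equation}
Since $H^1(\Gamma;L)=A^\Gamma\subset A^t$, this group is negligible.

Let $B^\pm=U^\pm\rtimes\langle t\rangle$ be the upper and lower triangular subgroups of $\Gamma$, with $U^\pm\cong\cO_F$. By Minkowski's theorem, $\cO_F$ and $\cO_E$ have $\bbZ$-bases whose conjugates are all bounded by $|D_F|^C$. So the Koszul complex for $H^*(U^\pm;L)$ has bounded rank and integer entries bounded by $|D_F|^C$. Its cohomology therefore has torsion of order at most $|D_F|^{C}$.

The element $t$ has no eigenvalue $1$ on $H^*(U^\pm;V)$, by the proof of Proposition~\ref{acyclic}. The Wang sequence now gives
\[
|H^1(B^\pm;A)|=|H^2(B^\pm;L)|\le|D_F|^Ce^{CR_F}.
\]
By Vaserstein \cite{Va}, $\Gamma$ is generated by $U^+$ and $U^-$. So $H^1(\Gamma;A)$ injects into the first cohomology of the amalgam $B^+*_{\langle t\rangle}B^-$. By the Mayer--Vietoris sequence,
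\[
|H^2(\Gamma;L)|\le|A^t|\,|H^1(B^+;A)|\,|H^1(B^-;A)| .
\]
Thus $H^2(\Gamma;L)$ is negligible for both choices of $L$. By Pontryagin duality, so is $H_1(\Gamma;L_F)$.

The virtual cohomological dimension of $\Gamma$ is $4$. Its dualizing module is $\St=\ker(\bbZ[\mathbb P^1(F)]\to\bbZ)$, see \cite[11.4]{BS}. By \cite[X.3.4]{Br}, $\widehat H^4(\Gamma;L_F)$ is the cokernel of the transfer from a torsion free normal subgroup of finite index. This transfer factors through the coinvariants $(\St\otimes L_F)_\Gamma$. There is an exact sequence
\[
H_1(\Gamma;L_F)\to(\St\otimes L_F)_\Gamma\to\bigoplus_{\text{cusps }x}(L_F)_{\Gamma_x}.
\]
There are $h_F$ cusps. Each $\Gamma_x$ contains a conjugate of $t$ under $\SL(2,F)$, because $\cO_F^2\cong\mathfrak a\oplus\mathfrak a^{-1}$ compatibly with $x$. As in \eqref{fixed}, the last term has order at most $e^{Ch_FR_F}$. So $H^4(\Gamma;L_F)$ is negligible.

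(2) Let $|D_F|>4$. Then $\Gamma=\PGL(2,\cO_F)$ is a lattice in $G=\PGL(2,\bbC)$, and it contains $\Gamma'=\PSL(2,\cO_F)$ with index two. Its action on $L_F\otimes\det$ differs from the action through $\rho$ by a character with values $\pm1$, which we take as $S$. Proposition~\ref{acyclic}(2) allows us to apply Theorem~\ref{main}.

As a module over $\SL(2,\bbZ)$, the lattice $L_F$ is a sum of two copies of $\Sym^{k_1}\bbZ^2\otimes\Sym^{k_2}\bbZ^2$. It has no nonzero invariants, since $k_1\neq k_2$. So $(V/L_F)^{\SL(2,\bbZ)}$ is finite, of order independent of $F$. It contains $H^1(\Gamma;L_F\otimes\det)$ and $H^1(\Gamma';L_F)_{\tor}$. Hence only $H^2$ contributes to the alternating sum, and \eqref{const} gives the asymptotic formula.

Finally, consider the restriction $H^2(\Gamma;L_F\otimes\det)\to H^2(\Gamma';L_F)$. As $L_F^{\Gamma'}=0$, its kernel is $H^1(\bbZ/2;H^1(\Gamma';L_F\otimes\det))$. By Lemma~\ref{boundary}, $H^1(\Gamma';L_F)$ has rank $O(h_F)$, and we have just bounded its torsion. So the kernel has order $2^{O(h_F)}$ and is negligible. This gives the lower bound for $\Gamma'$.
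\end{proof}

\end{document}
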